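\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fin}{\hfill$\blacksquare$}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{The poles of $|f|^{2\lambda}$:\\ Gelfand's problem has no algebraic solution.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract.}

\noindent Up to finitely many exceptions, the poles of the distribution $\int_X|f|^{2\lambda}\,\square$ and their orders are given by algebraic invariants of $f$. We prove that the exceptions admit no algebraic description, even for isolated singularities. The main theorem absorbs an arbitrary real polynomial weight into the holomorphic function. It follows that in a $\mu$-constant family the order of a pole can be prescribed along any chain of real algebraic sets. Two Galois conjugate polynomials can have different poles. The presence of a pole for a polynomial over $\QQ$ can be equivalent to the non-vanishing of a prescribed single-valued period. The phenomenon also occurs for the eigenvalue 1 of the monodromy.

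\bigskip
\noindent{\bf AMS Classification}: 32S25, 32S40, 14F10.

\smallskip
\noindent{\bf Key Words}: Hypersurface, Archimedean Zeta Function, Bernstein--Sato Polynomial, Canonical Hermitian Form, Periods.

\section*{R\'esum\'e.}

\noindent \`A un nombre fini d'exceptions pr\`es, les p\^oles de $\int_X|f|^{2\lambda}\,\square$ et leurs ordres sont donn\'es par des invariants alg\'ebriques de $f$. Nous montrons que ces exceptions \'echappent \`a toute description alg\'ebrique, m\^eme pour une singularit\'e isol\'ee. Le th\'eor\`eme principal absorbe dans la fonction holomorphe un poids polynomial r\'eel arbitraire. Ainsi, dans une famille \`a $\mu$ constant, l'ordre d'un p\^ole peut \^etre prescrit le long de toute cha\^ine d'ensembles alg\'ebriques r\'eels. Deux polyn\^omes conjugu\'es peuvent avoir des p\^oles diff\'erents, et la pr\'esence d'un p\^ole peut \'equivaloir \`a la non-nullit\'e d'une p\'eriode univalu\'ee donn\'ee.

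\section*{Introduction.}

\subsection{}
This article concerns Gelfand's problem [G.54] of determining the poles of $|f|^{2\lambda}$, for a holomorphic function $f$. The meromorphic continuation exists by [Be.G.69] and [At.70]. By [Be.72], each pole is a root of the Bernstein--Sato polynomial $b_f$ minus a non-negative integer.

The converse has been studied at length by Barlet. Every root has an integer translate which is a pole [B.84]. For an isolated singularity, the polar coefficients are values of a canonical Hermitian form on the cohomology of the Milnor fibre [B.85]. The tangling of strata raises the order of the poles, both for eigenvalues different from 1 [B.91] and for the eigenvalue 1 [B.05]. One would like to complete these results by an exact rule giving every pole with its order.

\subsection{}
Much of such a rule is now known. For reduced plane curves and for quasi-homogeneous isolated singularities, all the roots of $b_f$ are poles (Loeser [Lo.85]). Davis, L\H{o}rincz and Yang [D.L.Y.24] determine the first non-trivial pole and its order for any $f$. They also give a $\mathcal D$-module criterion for a root not to be a pole, which applies to an example of M.~Saito [S.21]. L\H{o}rincz and Yang [L.Y.26] determine all the poles and their orders, apart from finitely many exceptions. For $\mu$-constant families of plane branches, Blanco and G\'omez-L\'opez [Bl.G.26] show that the stratification by the poles is constructible, and that it is defined over $\QQ$ when the family is.

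All these criteria are algebraic: they give the same answer for $f$ and for the polynomial obtained by applying an automorphism of $\CC$ to its coefficients. We shall see that no criterion with this property can cover the remaining poles.

\subsection{Standing notation.}
Let $f:(\CC^n,0)\to(\CC,0)$ be a non-constant holomorphic germ, $K$ a $C^\infty$ germ and $\alpha>0$. We write $\ord(f,K;\alpha)$ for the order of the pole at $\lambda=-\alpha$ of the distribution
$$\int_X K\,|f|^{2\lambda}\,\square,$$
where $X$ is any small enough neighbourhood of $0$. This order is $0$ when there is no pole. We put $\ord(f;\alpha)=\ord(f,1;\alpha)$. For a polynomial, $b_f$ is the Bernstein--Sato polynomial at the origin. A \emph{real polynomial} on $\CC^n$ is a real-valued element of $\CC[x,\bar x]$. Lebesgue measure is written $dV$.

\subsection{The results.}
Our main result says that a weight $K$, which may be of any sign, can always be traded for a change of the holomorphic function.

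\subsubsection{Theorem 1.}
\emph{Let $f\in\CC[x]$ be non-constant with $f(0)=0$, and let $\beta$ be rational with $0<\beta<1/20$. Let $K_t(x)$ be a real polynomial in $(t,x)\in\CC^m\times\CC^n$. One can construct a rational number $\alpha$ with $4<\alpha<4+1/20$, and a polynomial $F_t(\xi)\in\CC[t,\xi_1,\dots,\xi_N]$ vanishing at $\xi=0$, such that for every $t\in\CC^m$:}
\begin{itemize}
\item[1)] $\ord(F_t;\alpha)=\ord(f,K_t;\beta)$;
\item[2)] \emph{the multiplicity of $-\alpha$ as a root of $b_{F_t}$ is at least this order;}
\item[3)] \emph{if $f$ has an isolated critical point at $0$, so has $F_t$, and its Milnor number does not depend on $t$.}
\end{itemize}
\emph{The coefficients of $F$ lie in the field generated by those of $f$ and $K$.}

\medskip
The bound on $\beta$ is no restriction for 1) and 2), since replacing $f$ by $f^M$ divides $\beta$ by $M$. Note that $K_t$ depends on $t$ and $\bar t$, whereas $F_t$ depends on $t$ alone.

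\subsubsection{Theorem 2.}
\emph{Let $Z_1\subset\dots\subset Z_k$ be real algebraic subsets of $\CC^m$. There are a polynomial $\mu$-constant family $(F_t)_{t\in\CC^m}$ of isolated singularities and a non-integral $\alpha\in\QQ$ such that}
$$\ord(F_t;\alpha)=\#\{\,j \ :\ t\notin Z_j\,\}\qquad\text{for all }t\in\CC^m.$$

\subsubsection{Corollary.}
\emph{For each $k\geq1$ there are a polynomial $F$ over $\QQ(\sqrt[4]{2})$ with an isolated singularity at $0$, and $\alpha\in\QQ$, with the following property. The distribution $|F|^{2\lambda}$ has a pole of order $k$ at $-\alpha$. For the conjugate $F'$ given by $\sqrt[4]{2}\mapsto i\sqrt[4]{2}$, the distribution $|F'|^{2\lambda}$ has no pole at $-\alpha$, although $-\alpha$ is a root of $b_{F'}=b_F$ of multiplicity at least $k$. The two germs have the same topological type.}

\medskip
Over $\QQ$ the difficulty takes another form. Let $\cP$ be the set of numbers
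$$\frac1{\pi^n}\int_{\CC^n}\frac{K(z)}{|Q(z)|^2}\,dV,$$
where $n\ge 1$, $0\ne Q\in\QQ[z]$, $K\in\QQ[z,\bar z]$ is real, and the integral converges absolutely. This is a $\QQ$-algebra. It contains the logarithms of the positive rationals and the single-valued multiple zeta values, in particular $\zeta(3),\zeta(5),\dots$ (see the Appendix).

\subsubsection{Theorem 3.}
\emph{For each $\Pi\in\cP$ one can construct a $\mu$-constant family of isolated singularities $F_t(\xi)\in\QQ[t,\xi]$, $t\in\CC$, and $\alpha\in\QQ$, such that $-\alpha$ is a pole of $|F_t|^{2\lambda}$ if and only if $\re t\neq\Pi$.}

\medskip
Thus the irrationality of $\Pi$, for instance of $\log2\cdot\log3$ or of $\zeta(2k+1)$, is equivalent to the presence of one pole for all rational members of a family. Taking $t=0$, an algorithm which finds the poles for isolated singularities over $\QQ$ would decide equality in $\cP$.

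The last statement concerns the eigenvalue 1 and is completely explicit. Put
\begin{equation}\label{g}
g_1=y_1^2+y_2^3,\quad g_2=y_1^3+y_2^2,\quad g_3=y_3^2+y_4^3,\quad g_4=y_3^3+y_4^2 .
\end{equation}

\subsubsection{Theorem 4.}
\emph{Let $(p_1,\dots,p_4)=(7,11,13,17)$ and $m_i=z_i^{p_i-2}$. The polynomials on $\CC^{12}$}
\begin{multline*}
F_t=g_1g_2+g_3g_4+\sum_{i=1}^4(z_i^{p_i}+w_i^{p_i})
+m_1m_2\,g_1+m_3m_4\,g_2\\+m_1m_3\,g_3+t\,m_2m_4\,g_4+\tfrac{1+t}{2}\,m_1m_2m_3m_4
\end{multline*}
\emph{form a $\mu$-constant family of isolated singularities. The pole of $|F_t|^{2\lambda}$ at $\lambda=-4$ is double if $\re t\neq0$, and simple if $\re t=0$.}

\medskip
The proofs rest on two constructions. The first is a hyperbolic plane for the canonical Hermitian form. If $e,Ne$ span a Jordan block, the vectors $Ne\otimes e$ and $e\otimes Ne$ of its tensor square are isotropic and pair non-trivially. Their combinations therefore have norm proportional to $A\bar B+B\bar A$. We take the Jordan block of A'Campo's curve [A.73]. The second construction is a $\mu$-constant deformation which makes one chosen combination appear a whole step earlier than everything else with the same eigenvalue.

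Saito's example [S.21] already combines a Jordan block with a deformation that lowers an exponent, and it is the closest antecedent of our construction. The behaviour of fibre integrals under sums in separate variables is studied in [B.10] and [Sa.10]. We work directly with oscillatory integrals, and no Hodge theory is needed.

We do not prove a converse to Theorem 3, and we have not tried to minimize the number of variables over number fields. Over $\CC$, the example of Section 7 shows that Galois invariance already fails in three variables.

\medskip
\noindent The article is organized as follows.
\begin{itemize}
\item[1.] Definitions and reminders.
\item[2.] Perturbations of higher weight.
\item[3.] The hyperbolic plane.
\item[4.] Construction of $F$. Proofs of Theorems 1 and 4.
\item[5.] Prescribed orders.
\item[6.] Periods.
\item[7.] A last example, in three variables.
\item[] Appendix: The algebra $\cP$.
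\end{itemize}

\section{Definitions and reminders.}

\subsection{}
Let $T(\tau)$, $\tau\in\CC$, $|\tau|\geq1$, be a continuous family of distributions on an open set $X$. We consider \emph{expansions}
$$T(\tau)\sim\sum_{a,b}\tau^{-a}\bar\tau^{-b}\,T_{a,b}(\log|\tau|^2).$$
Here $a,b\in\QQ$ with $a-b\in\ZZ$, and each $T_{a,b}$ is a polynomial whose coefficients are distributions. We require that for each $J$ only finitely many terms have $a+b\leq J$, and that after subtracting them the remainder is $O(|\tau|^{-J})$ on each test function. The coefficients are then unique.

The \emph{valuation} $\val T$ is the least value of $(a+b)/2$ that occurs. We write $T_\alpha$ for the diagonal coefficient $T_{\alpha,\alpha}$, and we agree that the zero polynomial has degree $-1$.

Multiplication by a smooth function acts termwise. By the Banach--Steinhaus theorem, the remainders are bounded on each compact set in the dual of some $C^k$ norm. So the expansion of a tensor product is the product of the expansions.

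\subsection{Theorem (see [B.82], [B.M.87]).}\label{fibre}
\emph{Let $f:(\CC^n,0)\to(\CC,0)$ be non-constant and let $X$ be small enough. Let $d$ be a common multiple of the multiplicities of $f$ on a log resolution. For $\varphi\in C_c^\infty(X)$, the density $\Psi_\varphi$ of $f_*(\varphi\,dV)$ is smooth on $\CC^*$. At $s=0$ it has an asymptotic expansion, which can be differentiated termwise,}
$$\Psi_\varphi(s)\sim\sum s^{a-1}\bar s^{\,b-1}\,\langle S_{a,b}(\log|s|^2),\varphi\rangle,\qquad a,b\in\tfrac1d\ZZ_{>0},\quad a-b\in\ZZ,$$
\emph{where the $S_{a,b}$ are polynomials of bounded degree whose coefficients are distributions.}\footnote{The theorem is often stated for integrals of $(n-1,n-1)$-forms over the fibres. The present form follows because a power of $f$ lies in the Jacobian ideal. The possible exponents are read from the poles of $f^k|f|^{2\lambda}$ and $\bar f^k|f|^{2\lambda}$ on the resolution.}

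\subsection{}
Put
$$E_f(\tau)=e^{\tau f-\bar\tau\bar f},\qquad \gamma(a)=\frac{\Gamma(a)}{\Gamma(1-a)}.$$
Then $\langle E_f,\varphi\rangle$ is the Fourier transform of $\Psi_\varphi$. By homogeneity, the Fourier transform of $s^{a-1}\bar s^{\,b-1}$ is a multiple of $\tau^{-a}\bar\tau^{-b}$ for $\tau\neq0$. For $a=b$ it is $\pi\gamma(a)|\tau|^{-2a}$. Logarithms are handled by differentiating in $a$ with $a-b$ fixed. Cutting off near $s=0$ changes the transform by a rapidly decreasing function.

Hence $E_f$ has an expansion with exponents $a,b\in\frac1d\ZZ_{>0}$, which can be differentiated termwise in $\tau$ and $\bar\tau$. For functions in separate variables, $E_{f+g}=E_f\otimes E_g$.

\subsection{Lemma.}\label{poles}
\emph{Let $\alpha>0$ be rational, let $K$ be smooth and let $X$ be small enough. If $\alpha\notin\ZZ$, then}
$$\ord(f,K;\alpha)=1+\deg\,(KE_f)_\alpha .$$
\emph{If $\alpha\in\ZZ$, then $\max(\ord(f,K;\alpha),1)=2+\deg\,(KE_f)_\alpha$.}

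\medskip
\noindent\emph{Proof.} Integrating $|s|^{2\lambda}\Psi_{K\varphi}$ in polar coordinates shows that the order of the pole is $1+\deg KS_{\alpha,\alpha}$. The Fourier transform of $|s|^{2\alpha-2}(\log|s|^2)^j$ is the value at $a=\alpha$ of $\partial_a^j(\pi\gamma(a)|\tau|^{-2a})$. The function $\gamma$ has simple zeros at the positive integers and no other positive zero. So the degree in the logarithm is preserved if $\alpha\notin\ZZ$, and drops by one if $\alpha\in\ZZ$. \fin

\subsection{}\label{one}
On $\CC$, let $\delta_{k,l}$ be the distribution which gives the Taylor coefficient of $z^k\bar z^l$ at $0$. For $f=z^p$ we have $\Psi_\varphi(s)=p^{-2}\sum_{z^p=s}|z|^{2-2p}\varphi(z)$, whence
\begin{equation}\label{zp}
E_{z^p}\sim\sum_{k\equiv l\ (p)}c_{k,l}\;\tau^{-\frac{k+1}p}\,\bar\tau^{-\frac{l+1}p}\,\delta_{k,l},
\qquad c_{k,k}=\frac\pi p\,\gamma\Big(\frac{k+1}p\Big).
\end{equation}
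We have $z^j\bar z^{j'}\delta_{k,l}=\delta_{k-j,l-j'}$, and this is zero if an index is negative.

\subsection{Lemma.}\label{first}
\emph{Let $g$ be a non-zero holomorphic germ and choose a log resolution of $fg$. For each component $D_i$ of the divisor of $f$, let $N_i$, $n_i$ and $\nu_i-1$ be the orders along $D_i$ of $f$, of $g$ and of the Jacobian. Put $\sigma=\min(\nu_i+n_i)/N_i$. Suppose that $\sigma\leq1/2$ and that all the $D_i$ giving this minimum lie over the origin. Let $k$ be the largest number of them having a common point. Then}
$$|g|^2E_f=|\tau|^{-2\sigma}R(\log|\tau|^2)\,\delta_0+(\text{terms of valuation}>\sigma),$$
\emph{where $R$ is a scalar polynomial of degree $k-1$.}

\medskip
\noindent\emph{Proof.} A non-diagonal term has $a,b>0$ and $|a-b|\geq1$, so its valuation exceeds $1/2$. The diagonal terms are given by the poles of $\int|g|^2|f|^{2\lambda}\varphi\,dV$.

On the resolution one sees that this integral converges for $\re\lambda>-\sigma$, and somewhat beyond if $\varphi(0)=0$. So the polar coefficients at $-\sigma$ are multiples of $\delta_0$. If $\varphi\geq0$ and $\varphi(0)>0$, the contributions of all the charts are non-negative for real $\lambda$. Their sum is comparable to $(\lambda+\sigma)^{-k}$ as $\lambda\downarrow-\sigma$. We conclude as in (\ref{poles}). \fin

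\section{Perturbations of higher weight.}

Let $P(z)=\sum_{i=1}^r z_i^{p_i}$ with $p_i\geq2$, and give $z_i$ and $\bar z_i$ the weight $1/p_i$. Let $g(v)$ be a non-constant polynomial in other variables $v$, with $g(0)=0$. We also allow the case where there are no variables $v$, with $g=0$ and $E_g=1$.

\subsection{Proposition.}\label{pert}
\emph{Let $G(v,z)$ be a polynomial whose monomials all have weight at least $1+\varepsilon$ in $z$, where $\varepsilon>0$. Put $F=g+P+G$. Near the origin:}
\begin{itemize}
\item[a)] \emph{The expansion of $E_F$ is the sum of the expansions of}
$$\frac{(\tau G)^j(-\bar\tau\bar G)^k}{j!\,k!}\,E_g\otimes E_P\qquad(j,k\geq0),$$
\emph{and the term of index $(j,k)$ has valuation at least $\varepsilon(j+k)/2$.}
\item[b)] \emph{If $g+P$ has an isolated critical point, so has $F$, with the same Milnor number.}
\end{itemize}

\noindent\emph{Proof.} Let $v$ vary in a bounded set and let $\eta\in[0,1]$. Put $s_\rho(z)=(\rho^{1/p_i}z_i)_i$. Choose $\chi\in C_c^\infty(\CC^r)$ equal to 1 near $0$, and set $\chi_\rho=\chi\circ s_\rho^{-1}$. Then $\chi_\rho-\chi_{\rho/2}$ is supported in $s_\rho(C)$, for a fixed compact set $C$ not containing $0$.

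On $C$ we have
$$(P+\eta G)\circ s_\rho=\rho\,(P+\eta G_\rho),$$
where $G_\rho$ and its derivatives are $O(\rho^\varepsilon)$. So there is $\rho_0$ such that, for $\rho\leq\rho_0$, the $z$-gradient of $P+\eta G_\rho$ is bounded below on $C$, uniformly in $v$ and $\eta$. Let $Z$ be a neighbourhood of $0$ on which $\chi_{\rho_0}=1$.

Let $M(z,\bar z)$ be a monomial of weight $W$, and let $\varphi(v,z)$ be a test function supported in $z\in Z$. We claim that, uniformly in $v$ and $\eta$,
\begin{equation}\label{est}
\int E_{P+\eta G}\,M\,\varphi\;dV(z)=O(|\tau|^{-W}).
\end{equation}
For large $|\tau|$, write $\chi_{\rho_0}$ as the sum of the $\chi_\rho-\chi_{\rho/2}$, over $\rho=2^{-j}\rho_0\geq1/|\tau|$, and of one function $\chi_{\rho'}$ with $\rho'<1/|\tau|$. The last piece contributes $O(|\tau|^{-W})$ because of the size of $M$. For each of the other pieces, rescale by $s_\rho$ and integrate by parts. This gives the bound $O(\rho^W(\rho|\tau|)^{-W-1})$. Summing over $\rho$ proves (\ref{est}).

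Now apply Taylor's formula in $\eta$:
$$E_{P+G}=\sum_{j<J}\frac{(\tau G-\bar\tau\bar G)^j}{j!}E_P+\int_0^1\frac{(1-\eta)^{J-1}}{(J-1)!}(\tau G-\bar\tau\bar G)^JE_{P+\eta G}\,d\eta .$$
By (\ref{est}), the integral in $z$ of the remainder against $\varphi$ is $O(|\tau|^{-\varepsilon J})$, uniformly in $v$. Likewise the term $(j,k)$ gives $O(|\tau|^{-\varepsilon(j+k)})$. Multiplying by $E_g$, which has modulus 1, and integrating in $v$, we get a).

The gradient bound shows that the critical points of $g+P+\eta G$ with $z\in Z$ satisfy $z=0$. Since $dG$ vanishes on $z=0$, they are the critical points of $g+P$. So the local degree of the gradient does not depend on $\eta$, which gives b). \fin

\section{The hyperbolic plane.}

\subsection{}
With the notation (\ref{g}), put $h=g_1g_2$ and $h'=g_3g_4$. These are two copies of A'Campo's curve, the union of two transverse cusps. Its minimal embedded resolution has a chain of five exceptional curves, with data
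$$(N,\nu)=(5,3),\ (10,5),\ (4,2),\ (10,5),\ (5,3).$$
So the exponents of $E_h$ lie in $\frac1{20}\ZZ$, and so do the valuations of its terms. Lemma (\ref{first}) applies with $g=1$, $\sigma=1/2$ and $k=2$. It gives
\begin{equation}\label{Eh}
E_h=|\tau|^{-1}(c\log|\tau|^2+c')\,\delta_0+\big(\text{valuation}\geq\tfrac12+\tfrac1{20}\big),\qquad c\neq0 .
\end{equation}
On $\CC^4$ put $H=E_h\otimes E_{h'}$, and consider the functions
$$\Lambda=\tfrac12+\tau h,\quad \Lambda'=\tfrac12+\tau h',\quad \Lambda_*=\tfrac12-\bar\tau\bar h,\quad \Lambda'_*=\tfrac12-\bar\tau\bar h'.$$

\subsection{Lemma.}\label{hyp}
\begin{itemize}
\item[a)] \emph{Let $\Delta\in\{1,\tau h,\tau h'\}$ and $\Delta_*\in\{1,\bar\tau\bar h,\bar\tau\bar h'\}$. Modulo terms of valuation at least $1+\frac1{20}$, the expansion of $\Delta\Delta_*H$ is $|\tau|^{-2}\delta_0$ times a scalar polynomial in $\log|\tau|^2$.}
\item[b)] \emph{Modulo the same terms,}
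$$\Lambda\Lambda_*H\equiv\Lambda'\Lambda'_*H\equiv0,\qquad\Lambda\Lambda'_*H\equiv\Lambda'\Lambda_*H\equiv c^2|\tau|^{-2}\delta_0 .$$
\end{itemize}

\noindent\emph{Proof.} Put $\theta=\tau\partial_\tau$. We have
$$\tau hE_h=\theta E_h,\qquad -\bar\tau\bar hE_h=\bar\theta E_h,\qquad -|\tau h|^2E_h=\theta\bar\theta E_h .$$
The operators $\theta$ and $\bar\theta$ preserve the exponents of each term, so a) follows from (\ref{Eh}).

Each of $\theta+\frac12$ and $\bar\theta+\frac12$ sends $|\tau|^{-1}\log|\tau|^2$ to $|\tau|^{-1}$ and kills $|\tau|^{-1}$. Modulo valuation at least $\frac12+\frac1{20}$, we therefore have $\Lambda E_h\equiv\Lambda_*E_h\equiv c|\tau|^{-1}\delta_0$ and $\Lambda\Lambda_*E_h\equiv0$. Taking tensor products gives b). \fin

\section{Construction of $F$. Proofs of Theorems 1 and 4.}

\subsection{}
Let $f(x)$ be a non-constant polynomial with $f(0)=0$, and let $A,B\in\CC[x]$. We again allow the case where there are no variables $x$. Then $E_f=1$, and $A,B$ are constants.

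Let $d$ be a multiple of 20 such that the exponents of $E_f$ lie in $\frac1d\ZZ$. Choose distinct primes $p_1,\dots,p_4\geq7$ which do not divide $d$. Put
\begin{align*}
P&=\sum_{i=1}^4(z_i^{p_i}+w_i^{p_i}),\qquad m_i=z_i^{p_i-2},\\
G&=m_1m_2\,g_1+m_3m_4\,Ag_2+m_1m_3\,g_3+m_2m_4\,Bg_4+\tfrac12\,m_1m_2m_3m_4\,(A+B),\\
F&=f+h+h'+P+G .
\end{align*}
Each $m_i$ has weight at least $5/7$, so Proposition (\ref{pert}) applies with $g=f+h+h'$. For an expansion $T$, let $[T]$ be the sum of the terms whose exponents lie in $\frac1d\ZZ$.

\subsection{Proposition.}\label{main}
\emph{Put $\kappa=\prod_i\pi^2/p_i^2$. Modulo terms of valuation at least $4+\frac1{20}$,}
$$[E_F]\equiv-\kappa c^2\,|\tau|^{-8}\,(A\bar B+B\bar A)\,E_f\otimes\delta_0,$$
\emph{where $\delta_0$ is the Dirac mass in the variables $y,z,w$.}

\subsection{Proof.}
All the exponents of $E_f\otimes H$ lie in $\frac1d\ZZ$. By (\ref{pert}), $[E_F]$ is therefore obtained by expanding
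$$e^{\tau G}\,e^{-\bar\tau\bar G}\,E_f\otimes H\otimes[E_P].$$

\smallskip
\noindent\emph{The terms of $[E_P]$.} By (\ref{zp}), a term of $E_P$ is a multiple of
$$\bigotimes_i\delta_{k_i,l_i}(z_i)\otimes\delta_{k'_i,l'_i}(w_i),$$
and its exponent of $\tau^{-1}$ is $\sum_i(k_i+k'_i+2)/p_i$. The $p_i$ are distinct and prime to $d$. So the term belongs to $[E_P]$ exactly when
$$k_i+k'_i+2=p_i(1+v_i)\quad\text{with integers }v_i\geq0 .$$
Its exponent is then $4+v$, where $v=\sum v_i$. The same description holds for $l_i,l'_i$ and $\bar\tau$.

\smallskip
\noindent\emph{The holomorphic half of a term.} A term of $e^{\tau G}$ is a product of $n_1$ factors taken among the first four summands of $\tau G$ and of $n_2$ factors equal to the last summand. It has the form
$$\tau^{n_1+n_2}\,U(x,y)\prod_im_i^{j_i},\qquad\sum_ij_i=2n_1+4n_2 .$$
If $n_1\geq1$, the polynomial $U$ vanishes on $y=0$.

This product kills the above term of $[E_P]$ unless $k_i\geq j_i(p_i-2)$ for all $i$. That condition gives $v_i\geq(j_i-1)(1-2/p_i)$. Since $v_i\geq0$ and $p_i\geq7$, we get
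\begin{equation}\label{count}
v_i\geq\tfrac57(j_i-1),\qquad v\geq\tfrac{10}7(n_1+2n_2-2).
\end{equation}
The choice of a term of $e^{\tau G}$ and of the indices $k_i,k_i'$ thus contributes a factor $\tau^{e-4}U$, where $e=n_1+n_2-v$. We call this factor a \emph{half}. We claim that one of the following holds:
\begin{itemize}
\item[(i)] $v=0$ and all $j_i=1$, so that $k_i=p_i-2$ and $k'_i=0$;
\item[(ii)] $e\leq0$;
\item[(iii)] $e=1$ and $U$ vanishes on $y=0$.
\end{itemize}
We distinguish three cases.

If $n_1+2n_2\leq1$, then $n_2=0$ and $e\leq n_1\leq1$. This gives (ii) or (iii).

If $n_1+2n_2=2$ and $v=0$, then (\ref{count}) forces $j_i\leq1$ for all $i$. As $\sum j_i=4$, we are in case (i).

In all the remaining cases $v\geq n_1+2n_2-1$. This is clear if $n_1+2n_2=2$ and $v\geq1$. If $n_1+2n_2\geq3$, it follows from (\ref{count}) because $v$ is an integer. Hence $e\leq1-n_2$. Either (ii) holds, or $e=1$, $n_2=0$ and $n_1\geq2$, which is (iii). This proves the claim.

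The halves of type (i) come from the coefficient of $m_1m_2m_3m_4$ in $e^{\tau G}$. Their sum is
$$\tau^{-4}\Big(\tau^2(Ag_1g_2+Bg_3g_4)+\frac\tau2(A+B)\Big)=\tau^{-3}(A\Lambda+B\Lambda').$$
In particular, each of them is $\tau^{-3}$ times a polynomial in $x$ times one of the factors $\Delta$ of (\ref{hyp}).

The antiholomorphic halves are classified in the same way. Those of type (i) add up to $-\bar\tau^{-3}(\bar A\Lambda_*+\bar B\Lambda'_*)$.

\smallskip
\noindent\emph{Products of two halves.} Each term of $[E_F]$ is a constant times the product of two halves, times $E_f\otimes H$, tensored with a distribution in $(z,w)$ independent of $\tau$. Recall that $\val E_f\geq0$, and apply (\ref{hyp}) a).

If one half is of type (ii), the valuation is at least $\frac72+1$. If one half is of type (iii), its factor $U$ kills the Dirac mass in $y$, and the valuation is at least $3+1+\frac1{20}$. So only the products of two halves of type (i) remain.

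For these products the distribution in $(z,w)$ is $\delta_0$. By (\ref{zp}), the constant is
$$\prod_i\frac{\pi^2}{p_i^2}\,\gamma\Big(1-\frac1{p_i}\Big)\gamma\Big(\frac1{p_i}\Big)=\kappa .$$
Their sum is therefore
$$-\kappa\,|\tau|^{-6}(A\Lambda+B\Lambda')(\bar A\Lambda_*+\bar B\Lambda'_*)\,E_f\otimes H\otimes\delta_0,$$
and (\ref{hyp}) b) completes the proof. \fin

\subsection{Proof of Theorem 4.}
Take no variables $x$, and take $d=20$, $A=1$, $B=t$. The family is $\mu$-constant by (\ref{pert}) b). Proposition (\ref{main}) gives
$$(E_{F_t})_4=-\kappa c^2(t+\bar t)\,\delta_0 .$$
By (\ref{poles}), the pole at $-4$ is double when $\re t\neq0$ and at most simple otherwise. The smooth points of $F_t=0$ always produce a simple pole. \fin

\subsection{Proof of Theorem 1.}
Being real, $K_t$ is the half-sum of its monomials and of their conjugates. So we can write
$$K_t=\sum_{j=1}^r(A_j\bar B_j+B_j\bar A_j),\qquad A_j,B_j\in\CC[t,x],\quad r\ge1,$$
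where the $A_j,B_j$ have coefficients in the field generated by those of $K$.

Let $d_0$ be a multiple of 20 such that $\frac1{d_0}\ZZ$ contains $\beta$ and the exponents of $E_f$. Choose a prime $q$, not dividing $d_0$, so large that
$$\beta'=\beta+\frac{r+1}q<\frac1{20}.$$
In new variables $u_1,\dots,u_r$, put
$$\tilde f=f+\sum_ju_j^q,\qquad A=\sum_ju_jA_j,\qquad B=\sum_ju_jB_j .$$

We first compute $(E_{\tilde f})_{\beta'}$. Consider the product of a term of $E_f$ with exponents $(a,b)$ and of the term $\delta_{k,l}$ of $E_{\sum u_j^q}$, where $k,l\in\mathbb N^r$. For it to contribute we need
$$\beta-a=\frac{|k|-1}q .$$
This number lies in $\frac1{d_0}\ZZ\cap\frac1q\ZZ=\ZZ$, and it is larger than $-1$ and smaller than 1. So $a=\beta$ and $|k|=1$. Likewise $b=\beta$ and $|l|=1$. The congruences in (\ref{zp}) then force $k=l$. We obtain
\begin{equation}\label{sum}
\big((A\bar B+B\bar A)E_{\tilde f}\big)_{\beta'}=c_{1,1}\,c_{0,0}^{\,r-1}\,(K_tE_f)_\beta\otimes\delta_0,
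\end{equation}
where the constants are those of (\ref{zp}) for $p=q$. They are non-zero.

Let $F_t$ be the polynomial of Proposition (\ref{main}) for $\tilde f$, $A$, $B$ and $d=d_0q$. Put $\alpha=4+\beta'$. By (\ref{main}) and (\ref{sum}), $(E_{F_t})_\alpha$ is a non-zero constant times $(K_tE_f)_\beta\otimes\delta_0$. Neither $\alpha$ nor $\beta$ is an integer, so (\ref{poles}) gives 1). Assertion 3) follows from (\ref{pert}) b), because $\tilde f+h+h'+P$ does not depend on $t$.

For 2), write $F=F_t$. Since $\val[E_F]\geq4$ and $FE_F=\partial_\tau E_F$, we have $\val[FE_F]\geq\frac92>\alpha$. By (\ref{poles}), $F|F|^{2\lambda}$ is holomorphic at $-\alpha$. Near the origin, the Bernstein identity gives
$$b_F(\lambda)\,|F|^{2\lambda}=\mathcal Q(\lambda)\big(F|F|^{2\lambda}\big),$$
where $\mathcal Q(\lambda)$ is a holomorphic differential operator depending polynomially on $\lambda$. So $b_F(\lambda)|F|^{2\lambda}$ is holomorphic at $-\alpha$, which is 2). \fin

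\section{Prescribed orders.}

\subsection{}\label{curve}
For $M\geq4$ consider the reduced plane curve
$$\phi(x,y)=x^My^M+x^{3M}+y^{3M}.$$
It is non-degenerate for its Newton polygon. It is resolved by the toric modification whose exceptional curves have the weights $(2,1)$, $(1,1)$, $(1,2)$. Their data are
$$(N,\nu)=(3M,3),\ (2M,2),\ (3M,3).$$
For $g=xy$, the three ratios in (\ref{first}) all equal $2/M$. For $g=x^3$, they are $3/M$, $5/(2M)$ and $2/M$.

So $|xy|^2E_\phi$ and $|x|^6E_\phi$ both have valuation $2/M$. Their first terms are $|\tau|^{-4/M}\delta_0$ times polynomials in $\log|\tau|^2$, of degrees 1 and 0 respectively.

\subsection{Proof of Theorem 2.}
Adding $\CC^m$ at the end of the chain if necessary, we may assume $k\geq2$. Write $Z_j=\{R_j=0\}$ with $R_j$ a real polynomial. Take $M>40(k-1)$, and put
$$f=\sum_{i=1}^{k-1}\phi(x_i,y_i),\qquad\beta=\frac{2(k-1)}M,$$
$$K^{(j)}=\prod_{1\le i<j}|x_iy_i|^2\prod_{j\leq i\leq k-1}|x_i|^6,\qquad K_t=\sum_{j=1}^kR_j(t)\,K^{(j)} .$$
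The function $f$ has an isolated critical point. By (\ref{curve}), $(K^{(j)}E_f)_\beta$ is $\delta_0$ times a polynomial of degree exactly $j-1$.

By (\ref{poles}), $\ord(f,K_t;\beta)$ is therefore the largest $j$ such that $R_j(t)\neq0$, or $0$ if there is none. Since the $Z_j$ increase, this is the number of $j$ with $t\notin Z_j$. It remains to apply Theorem 1. \fin

\subsection{Proof of the Corollary.}
Take $m=1$ and $R_1=\dots=R_k=t+\bar t$. The family $F_t$ then has rational coefficients. The pole at $-\alpha$ has order $k$ for $F=F_{\sqrt[4]2}$, and it is absent for $F'=F_{i\sqrt[4]2}$.

An automorphism of $\CC$ carries a Bernstein identity for $F$ to one for $F'$, and $b_F$ has rational roots [K.76]. Hence $b_{F'}=b_F$. Assertion 2) of Theorem 1, applied to $F$, gives the bound on the multiplicity. Finally, $F$ and $F'$ belong to a connected $\mu$-constant family in more than three variables, so they have the same topological type [L.R.76]. \fin

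\subsection{Remark.}
The Corollary also holds for the distributions on the whole of $\CC^N$. Add $\sum c_i\xi_i^D$ to $F$ and to $F'$, with $D$ large and general $c_i\in\QQ$. By finite determinacy, the germs at $0$ change only by a change of coordinates. By Bertini's theorem, the hypersurfaces become smooth away from $0$. Smooth points contribute only poles at integers.

\section{Periods.}

\subsection{}
Let $0\neq Q\in\CC[z_1,\dots,z_n]$, and let $K$ be a real polynomial such that $K/|Q|^2$ is integrable on $\CC^n$. Call $I$ its integral. Choose $e$ such that $K$ has degree at most $e$ in $z$ and in $\bar z$, and such that $D=e+n+1\geq\deg Q$. For $x=(x_0,x')\in\CC^{n+1}$ put
$$\tilde K=|x_0|^{2e}K(x'/x_0),\qquad\tilde Q=x_0^D\,Q(x'/x_0),$$
$$R=\sum_{i=0}^nx_i^{21D+1},\qquad f=\tilde Q^{21}+R,\qquad\beta=\frac1{21}.$$

\subsection{Lemma.}\label{per}
\emph{The function $f$ has an isolated critical point at $0$. The order $\ord(f,\tilde K;\beta)$ equals 1 if $I\neq0$, and equals 0 if $I=0$.}

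\medskip
\noindent\emph{Proof.} At a critical point close to $0$ we have $f=0$. Euler's identity gives $21D\,\tilde Q^{21}+(21D+1)R=0$ there as well. So $\tilde Q=0$, hence $dR=df=0$, and $x=0$.

Let $S$ be the unit sphere of $\CC^{n+1}$, with its usual measure $d\sigma$. The function $\tilde K/|\tilde Q|^2$ is homogeneous of degree $-2(n+1)$. Comparing polar coordinates with the coordinates $x=(x_0,x_0z)$ shows that it is integrable on $S$, with integral $2\pi I$.

For a test function $\varphi$ and $0\leq b<\beta$, polar coordinates give
$$\int\tilde K\,|f|^{-2b}\varphi\,dV=\int_0^\infty r^{42D(\beta-b)-1}\,\Phi(r,b)\,dr .$$
Here, after averaging over the circle action on $S$,
$$\Phi(r,b)=\int_S\tilde K(\zeta)\int_0^{2\pi}\big|\tilde Q(\zeta)^{21}+re^{i\omega}R(\zeta)\big|^{-2b}\,\varphi(re^{i\omega}\zeta)\,\frac{d\omega}{2\pi}\,d\sigma(\zeta).$$
Since $2\beta<1$, the mean over $\omega$ of $|1+\rho e^{i\omega}|^{-2b}$ is bounded uniformly for $\rho\in\CC$ and $0\leq b\leq\beta$. So the integrand on $S$ is dominated by a constant times $|\tilde K|\,|\tilde Q|^{-42b}$, hence by a constant times $|\tilde K|/|\tilde Q|^2$.

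It follows that all these integrals converge absolutely and that $\Phi$ is bounded. By dominated convergence, $\Phi(r,b)\to2\pi I\varphi(0)$ as $(r,b)\to(0,\beta)$. Also $\Phi$ vanishes for large $r$. Therefore
$$\lim_{b\uparrow\beta}\ (\beta-b)\int\tilde K\,|f|^{-2b}\varphi\,dV=\frac{\pi I}{21D}\,\varphi(0).$$
The integral is the restriction of a meromorphic function of $b$, so the lemma follows. \fin

\subsection{Proof of Theorem 3.}
Write $\Pi=\pi^{-n}\int K/|Q|^2$. By the Appendix, and after passing to a common denominator, we also have $1=\pi^{-n}\int K'/|Q|^2$ with $K'\in\QQ[z,\bar z]$ real. Put
$$K_t=K-\tfrac12(t+\bar t)K' .$$
The integral of $K_t/|Q|^2$ is $\pi^n(\Pi-\re t)$. Apply (\ref{per}) with one value of $e$ for all $t$, so that $f$ does not depend on $t$. Then apply Theorem 1 to $f$, $\tilde K_t$ and $\beta=1/21$. All the coefficients are rational. \fin

\section{A last example, in three variables.}

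The hyperbolic plane was needed to obtain cancellations at algebraic values of the parameter. If transcendental values are allowed, the signs coming from $e^{-\bar\tau\bar G}$ are enough.

\subsection{Proposition.}
\emph{Let $f_t=x^8+y^8+z^7+x^3y^3z^2+t\,x^2y^2z^4$. Then $-13/28$ is a pole of $|f_t|^{2\lambda}$ at the origin if and only if}
$$|t|\neq\frac{\gamma(7/8)}{2\,\gamma(3/8)} .$$

\noindent\emph{Proof.} Apply (\ref{pert}) with $P=x^8+y^8+z^7$. The two monomials of $G$ have weights $1+\frac1{28}$ and $1+\frac2{28}$, and the weights of the three variables add up to $\frac{11}{28}$.

Consider a term which uses these monomials $j_1$ and $j_2$ times, together with a holomorphic monomial of weight $W$ from the Taylor series of the test function. Its exponent of $\tau^{-1}$ is
$$\frac{11+j_1+2j_2}{28}+W .$$
Each variable has weight larger than $2/28$. So the exponent $13/28$ requires $W=0$ and $j_1+2j_2=2$. The same holds for $\bar\tau$. The relevant amplitude is thus
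$$\big(\tfrac12\tau^2x^6y^6z^4+t\,\tau\,x^2y^2z^4\big)\big(\tfrac12\bar\tau^2\bar x^6\bar y^6\bar z^4-\bar t\,\bar\tau\,\bar x^2\bar y^2\bar z^4\big).$$
The cross terms contribute nothing, by (\ref{zp}), since $6\not\equiv2\pmod 8$. We find
$$(E_{f_t})_{13/28}=\frac{\pi^3}{448}\,\gamma(5/7)\Big(\tfrac14\gamma(7/8)^2-|t|^2\gamma(3/8)^2\Big)\,\delta_0,$$
and we conclude by (\ref{poles}). \fin

\subsection{}
This circle contains transcendental numbers, and each of them is carried off the circle by some automorphism of $\CC$. So the set of poles is not invariant under $\mathrm{Aut}(\CC)$ for isolated singularities in $\CC^3$. Three is the least possible number of variables: for a reduced plane curve, the set of poles is determined by $b_f$ [Lo.85, Th.~1.9].

\section*{Appendix: The algebra $\cP$.}

For rational $c>0$ put
$$\chi_c(z)=\re\frac{z^3}{z^3-c^3}=\frac{|z|^6-c^3\re z^3}{|z^3-c^3|^2}.$$
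The geometric series shows that the mean of $\chi_c$ on the circle $|z|=r$ is 1 for $r>c$ and 0 for $r<c$. Moreover $\chi_c$ is locally integrable, it is $O(|z|^3)$ at $0$, and it is $1+O(|z|^{-3})$ at infinity. We thus have the absolutely convergent integrals
$$\frac1\pi\int_\CC\frac{\chi_1}{|z|^4}\,dV=1,\qquad\frac1\pi\int_\CC\frac{\chi_1-\chi_c}{|z|^2}\,dV=2\log c .$$

By Fubini's theorem, $\cP$ is stable under products. Multiplying by the first integral raises the dimension $n$ without changing the value, and it represents 1 in every dimension. So any two elements can be written with the same $n$ and the same $Q$. Hence $\cP$ is a $\QQ$-algebra, and it contains every $\log c$.

Brown and Dupont [Br.D.21] express each single-valued multiple zeta value of weight $n$ as an absolutely convergent integral
$$\pm(2\pi i)^{-n}\int_{\CC^n}\nu\wedge\bar\omega,$$
where $\nu$ and $\omega$ are rational $n$-forms defined over $\QQ$. Taking the real part shows that these numbers belong to $\cP$. They include $2\zeta(2k+1)$ for all $k\geq1$.

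\section{Bibliography.}

\begin{itemize}
\item[] [A.73] A'Campo, N. \emph{Sur la monodromie des singularit\'es isol\'ees d'hypersurfaces complexes}, Invent. Math. 20 (1973) p.147-169.

\item[] [At.70] Atiyah, M.F. \emph{Resolution of singularities and division of distributions}, Comm. Pure Appl. Math. 23 (1970) p.145-150.

\item[] [B.82] Barlet, D. \emph{D\'eveloppement asymptotique des fonctions obtenues par int\'egration sur les fibres}, Invent. Math. 68 (1982) p.129-174.

\item[] [B.84] Barlet, D. \emph{Contribution effective de la monodromie aux d\'eveloppements asymptotiques}, Ann. Scient. ENS 17 (1984) p.293-315.

\item[] [B.85] Barlet, D. \emph{Forme hermitienne canonique sur la cohomologie de la fibre de Milnor d'une hypersurface \`a singularit\'e isol\'ee}, Invent. Math. 81 (1985) p.115-153.

\item[] [B.91] Barlet, D. \emph{Interaction de strates cons\'ecutives pour les cycles \'evanescents}, Ann. Scient. ENS 24 (1991) p.401-506.

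\item[] [B.05] Barlet, D. \emph{Interaction de strates cons\'ecutives pour les cycles \'evanescents III: le cas de la valeur propre 1}, with an appendix by C. Sabbah, arXiv preprint (2005).

\item[] [B.10] Barlet, D. \emph{Un th\'eor\`eme \`a la ``Thom-Sebastiani'' pour les int\'egrales-fibres}, Ann. Inst. Fourier 60 (2010) p.319-353.

\item[] [B.M.87] Barlet, D. and Maire, H.-M. \emph{D\'eveloppements asymptotiques, transformation de Mellin complexe et int\'egration sur les fibres}, Lect. Notes in Math. 1295, Springer (1987) p.11-23.

\item[] [Be.72] Bernstein, J. \emph{The analytic continuation of generalized functions with respect to a parameter}, Funct. Anal. Appl. 6 (1972).

\item[] [Be.G.69] Bernstein, J. and Gelfand, S. \emph{Meromorphic property of the functions $P^\lambda$}, Funct. Anal. Appl. 3 (1969).

\item[] [Bl.G.26] Blanco, G. and G\'omez-L\'opez, R. \emph{Stratification of $\mu$-constant plane branch families by poles of the complex zeta function}, arXiv:2612.38831.

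\item[] [Br.D.21] Brown, F. and Dupont, C. \emph{Single-valued integration and double copy}, J. reine angew. Math. 775 (2021), arXiv:1810.07682.

\item[] [D.L.Y.24] Davis, D., L\H{o}rincz, A.C. and Yang, R. \emph{Archimedean zeta functions, singularities, and Hodge theory}, arXiv:2412.07849.

\item[] [G.54] Gelfand, I.M. \emph{Some aspects of functional analysis and algebra}, Proc. Int. Congress of Mathematicians, Amsterdam 1954, vol.~1.

\item[] [K.76] Kashiwara, M. \emph{B-functions and holonomic systems}, Invent. Math. 38 (1976) p.33-53.

\item[] [L.R.76] L\^e D.T. and Ramanujam, C.P. \emph{The invariance of Milnor's number implies the invariance of the topological type}, Amer. J. Math. 98 (1976) p.67-78.

\item[] [Lo.85] Loeser, F. \emph{Quelques cons\'equences locales de la th\'eorie de Hodge}, Ann. Inst. Fourier 35 (1985) p.75-92.

\item[] [L.Y.26] L\H{o}rincz, A.C. and Yang, R. \emph{Filtrations on $\mathcal D$-modules and multiplicities of roots of Bernstein-Sato polynomials}, arXiv:2609.05215.

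\item[] [S.21] Saito, M. \emph{$D$-modules generated by rational powers of holomorphic functions}, Publ. RIMS 57 (2021), arXiv:1507.01877.

\item[] [Sa.10] Sabbah, C. \emph{Une remarque sur l'article ``Un th\'eor\`eme \`a la Thom-Sebastiani pour les int\'egrales-fibres'' de D. Barlet}, arXiv:1003.5589.
\end{itemize}

\end{document}
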